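\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eb{\varepsilon}
\def\Cal{\mathcal}
\def\one{\mathbf 1}
\def\dd{\mathbf d}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Rot}{curl}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Sharp exponents for the attractor dimension]{Sharp Grashof exponents for the attractor dimension of 2D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Temam's estimate $\dim_f\Cal A\le cG$ for the 2D Navier--Stokes equations with no-slip boundary conditions is sharp in the class of smooth bounded domains. Any such domain can be punctured by finitely many small discs so that, for a suitable force, the attractor has dimension at least $c'G$. The best previous lower bound was of order $G^{2/3}$. For periodic boundary conditions we remove the logarithm from the Constantin--Foias--Temam estimate, so that the maximal dimension is exactly of order $G^{2/3}$.
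\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The long-time motion of a viscous planar fluid takes place on a compact invariant set, the global attractor $\Cal A$. Its fractal dimension is finite and serves as a rigorous count of the degrees of freedom of the flow, see \cite{BV,Tem}. We study the growth of this dimension for the system
\begin{equation}\label{NS}
\partial_tu+(u,\nabla)u+\nabla p=\nu\Delta u+f,\qquad \divv u=0,
\end{equation}
in terms of the Grashof number $G=|\Omega|\,\|f\|_{L^2}/\nu^2$. There are two classical settings.

{\it Case I.} $\Omega\subset\R^2$ is a bounded domain and $u|_{\partial\Omega}=0$. The Lieb--Thirring inequality yields Temam's bound
\begin{equation}\label{up}
\dim_f\Cal A\le cG,
\end{equation}
with one absolute constant for all domains \cite{Tem,CI}. The first growing lower bound is due to Kostianko, Ilyin, Stone and Zelik \cite{KISZ}. Using many separated copies of Vishik's unstable vortex, they obtained $\dim_f\Cal A\ge c_\Omega G^{2/3}$ in every smooth simply connected domain. Their example is optimal when the force is measured in $H^{-1}$. They left open whether \eqref{up} can be improved in terms of $G$, as it can on the torus.

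{\it Case II.} $\Omega=[0,2\pi]^2$ with periodic boundary conditions and zero means. Liu \cite{Liu} found forces with $\dim_f\Cal A\ge cG^{2/3}$. Constantin, Foias and Temam \cite{CFT} proved
\begin{equation}\label{log}
\dim_f\Cal A\le cG^{2/3}\ln^{1/3}(1+G),
\end{equation}
see also \cite{DG}. To our knowledge the logarithmic gap has remained open, cf.\ \cite{GV}.

Our main result raises the exponent $2/3$ of \cite{KISZ} to the largest possible value.

\begin{theorem}\label{Th.main}
Let $\Omega$ be a smooth bounded domain and $B_0\Subset\Omega$ a disc. There are $c,G_0>0$ with the following property. For all $\nu>0$ and $G\ge G_0$, one can remove from $\Omega$ finitely many disjoint closed discs, lying in $B_0$ and of arbitrarily small total area, and choose $f\in L^2$ with Grashof number at most $G$, so that the no-slip problem \eqref{NS} in the remaining domain has an equilibrium with at least $cG$ unstable eigenvalues. In particular,
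$$\dim_f\Cal A\ge cG.$$
\end{theorem}

The holes depend on $G$, but the exponent $1$ is also reached in a single domain.

\begin{corollary}\label{Cor.fix}
Let $\varphi(G)\to\infty$ as $G\to\infty$, arbitrarily slowly. There are a bounded domain, smooth except at one boundary point, and forces with Grashof numbers $G_n\to\infty$ such that $\dim_f\Cal A\ge G_n/\varphi(G_n)$.
\end{corollary}

The periodic problem behaves differently.

\begin{theorem}\label{Th.per}
In Case II, $\dim_f\Cal A\le cG^{2/3}$ with an absolute constant $c$. By \cite{Liu}, this is sharp.
\end{theorem}

Thus the optimal universal exponent is $1$ with walls and $2/3$ on the torus. We do not determine the exponent for one fixed smooth domain. There the bound of \cite{KISZ} remains the best we know.

A heuristic count explains Theorem \ref{Th.main}. Let $\nu\sim\delta^2$. A force of size $\nu$ maintains a flow of order one. It has $G\sim\nu^{-1}$ and supplies power $\nu$. A cell of diameter $\delta$ and velocity $\delta$ has Reynolds number of order one and dissipates $\nu\delta^2$. So the power suffices for $\delta^{-2}\sim G$ unstable cells. In \cite{KISZ} every cell carries its own force, which is expensive in $L^2$. We instead drive all cells by the pressure produced by one large-scale flow.

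The proof has three ingredients. First, tiny holes imitate an arbitrary friction term $\sigma(x)u$, $\sigma\ge0$. This is the homogenization effect of Cioranescu and Murat \cite{CM}, established for fluids by Allaire \cite{All}. Second, friction together with the lift-up effect \cite{EP} makes a simple pressure-driven laminate unstable. We count its eigenvalues through traces, as is done for Toeplitz matrices with non-analytic symbols \cite{Wid}. Third, two counter-rotating vortices in contact act as a pump: viscosity pushes a stream of flux $\delta$ between them and raises its pressure by $\delta$. To balance all forces and torques, we arrange four vortices as a planetary gear. This gives a perturbation of a compactly supported non-radial Euler flow. Other flows of that kind were constructed, by different methods, in \cite{GPS,EFRS}.

Section \ref{s2} deals with friction and holes, and Section \ref{s3} with the laminate. The gear is constructed in Section \ref{s4} and turned into a pump in Section \ref{s5}. Section \ref{s6} counts the unstable eigenvalues, and Section \ref{s7} proves the results stated above. The short proof of Theorem \ref{Th.per} is independent of everything else.

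\section{Preliminaries I. Friction and perforated domains}\label{s2}
We write $\|\cdot\|$ for the $L^2$-norm and $\nabla^\perp=(\partial_2,-\partial_1)$. The space $V=V(\Omega)$ is the $H^1$-closure of the smooth solenoidal fields with compact support in $\Omega$. For bounded $\sigma\ge0$ consider the Brinkman system
\begin{equation}\label{Br}
-\nu\Delta u+(u,\nabla)u+\sigma u+\nabla p=f,\qquad u\in V.
\end{equation}
The linearization at $u$ is the operator
$$\Cal Lw=\nu\Delta w-(u,\nabla)w-(w,\nabla)u-\sigma w-\nabla q$$
on solenoidal fields, defined by its form on $V$. Let $\ind^+(u)$ be the number of its eigenvalues with positive real part, counted with algebraic multiplicity. For $\sigma=0$ the attractor contains the unstable manifold of $u$, so $\dim_f\Cal A\ge\ind^+(u)$, see \cite{BV}.

We say that subdomains $\Omega_n\subset\Omega$ {\it approximate} $\sigma$ if
\begin{equation}\label{Mosco}
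\liminf_{n\to\infty}\nu\|\nabla w_n\|^2\ge\nu\|\nabla w\|^2+(\sigma w,w)
\end{equation}
whenever $w_n\in V(\Omega_n)$ converge weakly in $V$ to $w$, and if every $w\in V$ is such a weak limit with $\nu\|\nabla w_n\|^2$ converging to the right-hand side.

\begin{lemma}\label{L.ind}
Let $\Omega_n$ approximate $\sigma$ and let $u$ solve \eqref{Br} with $f\in L^2$. Then \eqref{NS} in $\Omega_n$ has equilibria $u_n$ with forces $f_n$ such that $\|f_n-f\|\to0$ and $\ind^+(u_n)\ge\ind^+(u)$ for large $n$.
\end{lemma}
\begin{proof}
Solutions of the Stokes problem minimize the energy. Hence, if right-hand sides converge in $H^{-1}$, the Stokes solutions in $\Omega_n$ converge weakly in $V$ to the Stokes solution with friction $\sigma$.

Fix a large $\Lambda$. The Galerkin method gives steady solutions $u_n\in V(\Omega_n)$, bounded in $V$, with force $f_n=f-\Lambda(u_n-u)$. By compactness in $L^4$, any weak limit $u_\infty$ solves \eqref{Br} with force $f-\Lambda(u_\infty-u)$. For large $\Lambda$ the energy estimate gives $u_\infty=u$. So $u_n\to u$ in $L^4$ and $f_n\to f$ in $L^2$.

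In the same way, for large $\lambda$, weak convergence $g_n\rightharpoonup g$ in $L^2$ implies $(\lambda-\Cal L_n)^{-1}g_n\to(\lambda-\Cal L)^{-1}g$ in $L^2$. Here the resolvents are composed with the Leray projectors and extended by zero. Thus they converge in norm, and isolated eigenvalues persist with their multiplicities.
\end{proof}

The next lemma is a variable-density version of a result in \cite{All}. We include a proof.

\begin{lemma}\label{L.holes}
Every bounded $\sigma\ge0$ with compact support in $\Omega$ is approximated by domains obtained by removing finitely many disjoint discs. The discs lie arbitrarily close to the support of $\sigma$ and their total area tends to zero.
\end{lemma}
\begin{proof}
Take a square grid of mesh $h\to0$, with cell centers $x_j$ and cell averages $\sigma_j$ of $\sigma$. If $\sigma_j>0$, remove the disc with center $x_j$ and radius $r_j=h^2e^{-L_j}$, where $L_j=4\pi\nu/(\sigma_jh^2)$. Recall that $\|\nabla w\|=\|\Rot w\|$ on $V$.

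Let $w_n$ vanish on the holes, and let $m(s)$ be its mean over the circle $|x-x_j|=s$. Since $\Delta w_n=\nabla^\perp\Rot w_n$, the vector $m'(s)$ is, up to sign, the mean of $\Rot w_n$ times the unit tangent. So $2|m'|^2$ is at most the mean of $|\Rot w_n|^2$, and
$$\nu\int_{|x-x_j|<h^2}|\Rot w_n|^2\ge4\pi\nu\int_{r_j}^{h^2}|m'|^2s\,ds\ge\sigma_jh^2|m(h^2)|^2.$$
The vector $m(h^2)$ differs from the cell average of $w_n$ by at most $C|\ln h|^{1/2}\|\nabla w_n\|_{L^2(\rm cell)}$. Hence the sum of the right-hand sides tends to $(\sigma w,w)$. The discs $|x-x_j|<h^2$ have vanishing total area, so weak lower semicontinuity outside them gives \eqref{Mosco}.

For the converse it suffices to take smooth $w$, locally $w=\nabla^\perp\phi$. Using a cut-off at scale $h^2$, replace $\phi$ by its first-order Taylor polynomial in $|x-x_j|<h^2$. This changes $w$ by $o(1)$ in $H^1$. Then multiply the linear part of this polynomial by $\chi\big(L_j^{-1}\ln(|x-x_j|/r_j)\big)$, where $\chi$ is smooth, equals $0$ near $(-\infty,0]$ and equals $1$ near $[1,\infty)$. The energy in this disc is
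$$4\pi\nu L_j^{-1}|w(x_j)|^2\big(\|\chi'\|^2+o(1)\big)=\sigma_jh^2|w(x_j)|^2\big(\|\chi'\|^2+o(1)\big).$$
It remains to let $\|\chi'\|\to1$ slowly.
\end{proof}

\begin{definition}
A bounded vector field $\dd$ is a {\it drag} for $u$ if $|u|\,\dd=|\dd|\,u$ a.e. That is, $\dd$ is a nonnegative multiple of $u$ where $u\ne0$ and is arbitrary where $u=0$. Sums of drags are drags.
\end{definition}

We also need three facts from free boundary theory.
\begin{itemize}
\item[(F1)] If $w$ is continuous in the closed disc $|x-x_0|\le r$, $w<mr^2/4$ there, and $\Delta w\ge m>0$ on $\{w>0\}$, then $w(x_0)\le0$. This is the maximum principle for $w-m|x-x_0|^2/4$.
\item[(F2)] Let $\Delta w=F(x,w)$ in a disc, with $w$ and $F$ bounded, $F$ uniformly Lipschitz in $x$, and $F(x,t)+Ct$ nondecreasing in $t$. Then $\nabla^2w$ is locally bounded in terms of these data \cite{Sha}.
\item[(F3)] Let $w_n\ge0$ solve $\Delta w_n=f_n\one_{\{w_n>0\}}$, with $f_n\ge1/2$ bounded in $C^{1,\alpha}$. Suppose that $w_n\to w$ uniformly and that $\{w>0\}$ is one side of a smooth curve. Then, locally, the free boundaries of $w_n$ are graphs converging to this curve in $C^2$. See \cite{Caf,KN} and also \cite[Section 2.1]{SS}.
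\end{itemize}

\section{Preliminaries II. An unstable laminate}\label{s3}
In this section $\nu=1$, $y=x_2$, and $\langle\cdot\rangle$ is the mean in $y$. For large $W$, $a\in[0,20]$ and $P\in[30,90]$, put
$$U=W+a\cos y,\qquad\sigma_{a,P}(y)=\frac{P+U''-U'}{U}>0.$$
The field $u=(U(y),1)$ satisfies
\begin{equation}\label{lam}
-\Delta u+(u,\nabla)u+\sigma_{a,P}\,u=(P,\sigma_{a,P}(y)),
\end{equation}
which is a gradient. So $u$ solves the Brinkman system in $\R^2$ with no force. Let $\Cal L(k)$, $k\in\R\times[-\frac12,\frac12]$, be the Bloch fibers of its linearization. The trace per unit area of the cubed resolvent is
$$T_{a,P}(\lambda)=\frac1{4\pi^2}\int\Tr(\lambda-\Cal L(k))^{-3}\,dk.$$

\begin{lemma}\label{L.lam}
For large $W$ there are $\lambda_*>0$ and $(a_*,P_*)$ such that:
\begin{itemize}
\item[(i)] the functions $T_{a,P}$ are holomorphic and locally uniformly bounded in a common neighborhood of $(\lambda_*,\infty)$;
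\item[(ii)] $\Ree T_{a,P}\le C$ on $(\lambda_*,\lambda_*+1)$ for all $a,P$;
\item[(iii)] $\Ree T_{a_*,P_*}(\lambda)\to-\infty$ as $\lambda\downarrow\lambda_*$.
\end{itemize}
\end{lemma}
\begin{proof}
Use the basis $e_ne^{ik^n\cdot x}$, where $k^n=k+(0,n)$ and $e_n\perp k^n$ are unit vectors. Then $\lambda-\Cal L(k)=\operatorname{diag}(d_n)+\Cal B$, where
$$d_n=\lambda+|k^n|^2+i(Wk_1+k_2+n)$$
and $\Cal B$ is the compression of $w\mapsto(iak_1\cos y+\sigma)w+(U'w_2,0)$.

Let $\lambda\ge0$ and $|k_1|\ge K/W$, with $K$ a large absolute constant. Then $|d_n|\ge c(W|k_1|+|k^n|^2)$, while $\|\Cal B\|\le C(1+|k_1|)$. So the operator is invertible, and these $k$ give a bounded contribution to $T_{a,P}$.

Now let $|k_1|\le K/W$ and $k=\rho(\cos\theta,\sin\theta)$. Take $e_0=(-\sin\theta,\cos\theta)$ and $e_n=(1,0)+O(k_1)$ for $n\ne0$. All entries are analytic in $(\rho,\theta)$ up to $\rho=0$. Split the basis into $n=0$ and the rest, marked by $\perp$. Then $\Cal B_{00}=\langle\sigma\rangle$ and
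\begin{equation}\label{blocks}
\|\Cal B_{0\perp}\|+\|\Cal B_{\perp\perp}\|\le C/W,\qquad\|\Cal B_{\perp0}\|\le C(|\cos\theta|+1/W).
\end{equation}
For $\Ree\lambda\ge-1/8$ the $\perp$-block is invertible. The eigenvalues there are therefore the zeros of the Schur complement
$$S=d_0+\langle\sigma\rangle-\Cal B_{0\perp}(d_\perp+\Cal B_{\perp\perp})^{-1}\Cal B_{\perp0}.$$
By \eqref{blocks}, $\partial_\lambda S=1+O(1/W)$ and $\partial_\rho S=iW\cos\theta+O(1)$. For real $\lambda$ and $\rho=0$ the number $S$ is real, so $\operatorname{Im}S=\rho(W\cos\theta+O(1))$. If $S=0$ with $\rho>0$ and $\lambda\ge0$, then $|\cos\theta|\le C/W$. But in this case \eqref{blocks} gives $\Ree S\ge P/W-C/W^2>0$. Hence there is no spectrum on $[0,\infty)$ for $\rho>0$.

Let $\rho=0$. We have $\sigma=W^{-1}(P-a\cos y+a\sin y)+O(W^{-2})$, and $h=\frac a2(\cos y-\sin y)$ solves $-h''+h'=U'$. Therefore
$$S=\lambda+\langle\sigma\rangle+\sin\theta\cos\theta\,\langle\sigma h\rangle+O(W^{-2}+|\lambda|/W),\qquad\langle\sigma h\rangle=-\frac{a^2}{2W}+O(W^{-2}).$$
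By Rouch\'e's theorem, for small $\rho\le\rho_0$ there is exactly one eigenvalue $\Lambda(\rho,\theta)$ in $\Ree\lambda>-1/8$. It is simple, $\Lambda(0,\theta)$ is real, and
$$\Lambda(0,\theta)=W^{-1}\Big(\frac{a^2}4\sin2\theta-P\Big)+O(W^{-2}).$$
Let $\lambda_*$ be the maximum of $\Lambda(0,\theta)$ over $a,P,\theta$, attained at $(a_*,P_*,\theta_*)$. It is close to $70/W$, hence positive. Compactness now gives (i).

For $\lambda\in(\lambda_*,\lambda_*+1)$, the only unbounded part of $T_{a,P}$ is a constant multiple of $\iint(\lambda-\Lambda)^{-3}\rho\,d\rho\,d\theta$, taken over $\rho\le\rho_0$ and over those $\theta$ with $\Lambda(0,\theta)>0$. For such $\theta$ we have $|\cos\theta|\ge1/8$, so $z:=-\partial_\rho\Lambda(0,\theta)=iW\cos\theta\,(1+O(1/W))$. With $s=\lambda-\Lambda(0,\theta)>0$ we have $|s+z\rho|\ge c(s+\rho)$, and
$$\int_0^{\rho_0}\frac{\rho\,d\rho}{(s+z\rho+O(\rho^2))^3}=\frac1{2z^2s}+O(1+|\ln s|).$$
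The real part is at most $C-c/s$, which proves (ii). For $(a_*,P_*)$ we have $s\le\lambda-\lambda_*+C(\theta-\theta_*)^2$, which proves (iii).
\end{proof}

From now on $W$ is fixed.

\section{Touching vortices and the auxiliary equation}\label{s4}
We construct a stream function solving a semilinear elliptic equation. It depends on two parameters, $0<\delta\le\eb^4\ll1$. In this section all constants are independent of $\eb$ and $\delta$.

\subsection{The gear}
Let $j$ be the first positive zero of the Bessel function $J_1$, and let $\mu=j^2$. Put
$$\phi(x)=\mu^{-1}\big(1-J_0(j|x|)/J_0(j)\big)\ \text{ for }|x|\le1,\qquad\phi=0\ \text{ otherwise}.$$
In the unit disc $\phi>0$ and $\Delta\phi+\mu\phi=1$, and $\nabla\phi=0$ on its boundary.

Let $\phi_\eb$ be the radial solution of the same equation with zero Cauchy data at $|x|=3-2\eb$, continued up to the next zero $|x|=r_\eb$ of its derivative. Extend it by $0$ inside and by its final value $c_\eb$ outside. Note that $\mu c_\eb>1$. For $\xi\in[-1,1]$ set
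$$\psi_0(x)=\phi(x-p)+\phi(x+p)-\phi(x)-\phi_\eb(x),\qquad p=(2-\eb+\eb\xi,0).$$
This describes four {\it vortices}: two positive {\it planets} centered at $\pm p$, a negative {\it sun}, and a negative {\it ring}. Each planet overlaps the ring by $\eb(1+\xi)$ and the sun by $\eb(1-\xi)$. We work in the disc $B=\{|x|<r_0+1\}$ with even functions, $\psi(-x)=\psi(x)$.

For $\eb=0$ the vortices are tangent. Let $\Cal G$ be the Dirichlet Green operator of $-\Delta$ on their disjoint union, extended by zero.

\begin{lemma}\label{L.ker}
On even functions the kernel of $I-\mu\Cal G$ is spanned by
$$Z_i=\partial_i\phi(x-p_0)-\partial_i\phi(x+p_0),\qquad i=1,2,\quad p_0=(2,0).$$
\end{lemma}
\begin{proof}
In a unit disc the eigenspace of $\mu$ is spanned by $\partial_1\phi,\partial_2\phi$. For the sun these functions are odd. In the ring $\phi_0'>0$ is the ground state of the angular mode $1$. This mode is odd, and higher modes have larger eigenvalues. A radial eigenfunction $Y$ with eigenvalue $\mu$ cannot be the radial ground state, so it has an interior zero. Then $Y'$, which solves the same equation as $\phi_0'$, has two interior zeros. This contradicts Sturm's theorem.
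\end{proof}

\subsection{The dead zone}
Let $D$ be the upper of the two curvilinear quadrilaterals left between the vortices at $\eb=0$. Its cusps are $(\pm1,0)$ and $(\pm3,0)$. The flow $\nabla^\perp\psi_0$ is directed into $D$ at the {\it outlets} $(3,0)$ and $(-1,0)$, and out of $D$ at the {\it inlets} $(1,0)$ and $(-3,0)$. Let $\Cal B_i$ be the union of the discs of radius $i/100$ around these four points. For a parameter $\zeta\in[0,1]$, assign the level $A=1+\zeta$ to $(\pm1,0)$ and $A=2-\zeta$ to $(\pm3,0)$.

Each side of $D$ joins an outlet to an inlet. Call its midpoint a {\it site}. From each outlet draw three thin tubes in $D$. Two of them end at the sites of the adjacent sides. The middle one, the {\it through tube}, ends at the inlet on the same planet. The six tubes can be taken disjoint, and meeting $\Cal B_4$ only at their own ends.

On a thin neighborhood $\Cal O$ of $\overline D\setminus\Cal B_1$ choose smooth functions $\Psi,b,m$, affine in $\zeta$, as follows.
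\begin{itemize}
\item $\Psi$ is locally constant off the tubes and monotone across each of them. The three tubes of an outlet separate the values $A,1,-1,-A$, listed from the planet. Thus along each side of $D$, $\Psi$ has the sign of the vortex, and $|\Psi|$ falls from $A$ to $1$ at the site.
\item In a small box around a site take Cartesian coordinates $y$ in which the vortex lies above a graph of slope $1$ at the site and flows towards increasing $y_1$. There the tube is a strip $|y_1|\le\rm const$, and $|\Psi|$ is a nonincreasing function of $y_1$.
\item Each through tube passes straight through a rectangle $\Cal R\Subset D\setminus\Cal B_4$, in which $\Psi$ depends only on the transverse coordinate.
\item $\max\{1,|\Psi|\}\le b\le2$, and $b=|\Psi|$ near $\Cal O\setminus D$ and in the boxes. In $\Cal B_4$, $b=A$ at the outlets and $b=1$ at the inlets.
\item $0\le m\le K$, $m=0$ on $\Cal B_1$ and $m=K$ outside $\Cal B_2$. The constant $K$ depends only on this geometry and is specified in Lemma \ref{L.pin}.
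\end{itemize}

\subsection{The equation}
We define a function $\Cal F(x,t)$, even in $x$ and convex in $t$. In $\Cal O$ put
$$\Cal F(x,t)=\max\{|t|,\delta b\}+\delta m\,\big|[t]-\delta\Psi\big|,$$
where $[t]$ is the point of $[-\delta b,\delta b]$ nearest to $t$.

In $\Cal B_1$ put $\Cal F=\delta M(s/\eb,t/\delta)$, where $s=\pm x_2$ increases along the flow and
$$M(s,t)=\alpha_1(s)\max\{|t|,1\}+\alpha_2(s)q_{\kappa(s)}(t)+\alpha_3(s)\max\{|t|,A\}.$$
Here $q_\kappa(t)=(t^2+\kappa^2)/(2\kappa)$ for $|t|\le\kappa$, and $q_\kappa(t)=|t|$ otherwise. The smooth weights $\alpha_i\ge0$ add up to one. As $s$ runs through $[-1,1]$, three things happen in turn: all the weight moves monotonically from $\alpha_1$ to $\alpha_2$, with $\kappa=1$; then $\kappa$ grows from $1$ to $4$; then all the weight moves monotonically to $\alpha_3$. Since $q_1\le\max\{|t|,1\}$ and $q_4\ge\max\{|t|,A\}$,
\begin{equation}\label{M}
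M_s\le C\alpha_2\,q_\kappa''.
\end{equation}

In the outer zone $|x|>(3+r_0)/2$ put $\Cal F=|t|+\mu c_\eb\max\{0,-c_\eb-t\}$. Everywhere else put $\Cal F=|t|$. The discontinuities of $\Cal F$ in $x$ lie deep inside the vortices, at values of $t$ which our solutions do not take there.

\begin{theorem}\label{Th.aux}
For small $\eb$ and $0<\delta\le\eb^4$ there are $\xi,\zeta$ and an even $\psi\in W^{2,p}(B)$, $p<\infty$, such that
\begin{equation}\label{aux}
\Delta\psi+\mu\psi=\beta,\qquad\beta(x)\in\partial_t\Cal F(x,\psi(x)),
\end{equation}
$\psi=-c_\eb$ near $\partial B$, and $|\psi-\psi_0|\le C\eb^2$. In the $C\eb$-neighborhoods of the four contact points, $\nabla^\perp\psi\cdot\nabla s\ge c\eb$.
\end{theorem}

For even $h\in C(\overline B)$, let $\psi$ minimize $\int_B\big(\frac12|\nabla\psi|^2+\Cal F(x,\psi)-(\mu\psi_0+h)\psi\big)$ subject to $\psi=-c_\eb$ on $\partial B$. Then $\Delta\psi=\beta-\mu\psi_0-h$ with $\beta\in\partial_t\Cal F$. So $\psi$ is bounded in $W^{2,p}$ and depends continuously on $(h,\xi,\zeta)$.

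Let $d_+$ be the signed distance to the boundary of the planets, and $d_-$ the signed distance to the boundary of the union of the sun and $\{|x|>3-2\eb\}$. Both are positive inside.

\begin{lemma}\label{L.bar}
Let $\|h\|_\infty\le\eb$ and $\tau=\|h\|_\infty+\eb^2$. Then
\begin{equation}\label{bar}
\pm\psi\le4\delta+C(d_\pm+C\tau)_+^2,
\end{equation}
and $0\le\psi+c_\eb\le C(r_\eb-|x|+C\tau)_+^2$ in the outer zone. At depth at least $C\eb$ in a vortex, $|\psi|>4\delta$ and $\beta=\sgn\psi_0$. Finally,
\begin{equation}\label{rem}
\|\psi-\psi_0-\Cal Gh\|_\infty\le C\eb^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $\beta_0=\Delta\psi_0+\mu\psi_0$. In the overlaps $|\psi_0|\le C\eb^2$. Hence $\beta\ge\beta_0$ where $\psi>\psi_0+C\eb^2$, and $\beta\le\beta_0$ where $\psi<\psi_0-C\eb^2$. The maximum principle gives $|\psi-\psi_0|\le C\tau$. In the outer zone $\psi$ is superharmonic on $\{\psi<-c_\eb\}$, so this set is empty.

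Consider a planet, write $d=d_+$, and let $\Phi(d)=\frac12d_+^2+\dots$ be its profile, where $\Phi=0$ for $d\le0$. On $\{\psi>4\delta\}$ we have $\Delta\psi\ge1-\mu\Phi(d)-\tau$. For small $d_0$ and large $C_1$, the function $\bar\psi=(1-C_1\tau)\Phi(d+C_1\tau)$ satisfies
$$\Delta\bar\psi\le1-\mu\Phi(d)-\tau\ \text{ for }d<d_0,\qquad\bar\psi\ge\Phi(d_0)+C\tau\ge\psi\ \text{ for }d=d_0.$$
So $\psi\le4\delta+\bar\psi$ for $d<d_0$, which gives \eqref{bar} with the plus sign. The same argument applies to $-\psi$ at the sun and at the inner edge of the ring. It also applies to $\psi+c_\eb$ at the outer edge, with $\mu c_\eb-1$ in place of $1$ and without the term $4\delta$.

It follows that $|\psi-\psi_0|\le C\eb^2$ on the boundary of each vortex and outside the vortices. In the collar $0<d<d_0$ of a planet, $\Delta(\psi-\Phi)\le C\eb$ because $\beta\le1$. Hence $\psi\ge\Phi(d)-C\eb^2-C\eb d$, and this exceeds $4\delta$ for $d\ge C\eb$. The other collars are treated in the same way.

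Thus in each vortex $-\Delta(\psi-\psi_0)=h+\beta_0-\beta$, where $\beta_0-\beta$ is bounded and supported within $C\eb$ of the boundary. The Green potential of such a function is $O(\eb^2)$. Moving the boundary by $O(\eb)$ changes the Green potential of $h$ by $O(\eb\|h\|_\infty)$. This proves \eqref{rem}.
\end{proof}

Let $\Cal P$ be the orthogonal projector onto the span of $Z_1,Z_2$, and put $R=\psi-\psi_0-\Cal Gh$. By Lemma \ref{L.ker} and \eqref{rem}, the compact map
\begin{equation}\label{map}
h\mapsto\mu(I-\mu\Cal G)^{-1}(I-\Cal P)R
\end{equation}
preserves a ball $\|h\|_\infty\le C\eb^2$. At a fixed point,
$$\Delta\psi+\mu\psi=\beta+Z,\qquad Z:=\mu\Cal PR=O(\eb^2),\qquad|\psi-\psi_0|\le C\eb^2.$$
To remove $Z$ we use the force on the right planet $\Cal V$ and the total torque:
$$\Cal T_1=\int_{\Cal V}Z\,\partial_1\psi,\qquad\Cal T_2=\int_BZ\,\partial_\vartheta\psi,\qquad\partial_\vartheta=x_1\partial_2-x_2\partial_1.$$

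\begin{lemma}\label{L.force}
There are constants $c_1,\dots,c_4>0$ such that at every fixed point of \eqref{map}, uniformly as $\eb\to0$,
\begin{align*}
\eb^{-5/2}\Cal T_1&=c_1(1+\xi)^{5/2}-c_2(1-\xi)^{5/2}+o(1),\\
\delta^{-1}\Cal T_2&=c_3\zeta-c_4(1-\zeta)+o(1).
\end{align*}
\end{lemma}
\begin{proof}
Put $E=\nabla[\Cal F(x,\psi(x))]-\beta\nabla\psi$ and
$$\mathbb T=\nabla\psi\otimes\nabla\psi-\big(\tfrac12|\nabla\psi|^2-\tfrac\mu2\psi^2+\Cal F\big)I.$$
Then $\divv\mathbb T=Z\nabla\psi-E$. Let $N=\{x\in\Cal O:|\psi|\le\delta b\}$. A.e.\ on the sets where $\psi$ equals $\delta\Psi$ or $\pm\delta b$, both $\nabla\psi$ and $\Delta\psi$ are $O(\delta)$. Direct differentiation therefore gives
\begin{equation}\label{E}
E=\delta\eb^{-1}M_s\nabla s\ \text{ in }\Cal B_1,\qquad E=\delta\one_N\nabla b+O(\delta^2+\delta|Z|)\ \text{ in }\Cal O\setminus\Cal B_1.
\end{equation}
Outside $\Cal B_1\cup\Cal O\cup(-\Cal O)$ we have $E=0$. In $\Cal B_1$ the field $E$ is supported in the {\it pump zones} $\{|s|\le\eb,\ |\psi|\le4\delta\}$. By Lemma \ref{L.bar} they lie within $C\eb$ of the contact points, so $\int_{\Cal B_1}|E|\le C\delta\eb$.

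The tensor $\mathbb T$ is symmetric, and is a constant multiple of $I$ near $\partial B$. Hence $\Cal T_2=\int(x_1E_2-x_2E_1)$. By \eqref{bar} and (F1), applied to $\pm\psi-\delta b$, the set $N$ contains any given compact subset of $D\setminus\Cal B_1$ once $\eb$ is small. It also lies within $C\eb$ of $D$. Therefore
$$\frac{\Cal T_2}{2\delta}+o(1)=\int_D\partial_\vartheta b=\int_1^3\big(b_{\rm left}(r)-b_{\rm right}(r)\big)\,r\,dr,$$
where $b_{\rm left}$ and $b_{\rm right}$ are the values of $b$ on the two planet sides of $D$. The functions $b_{\rm left}-1$ and $b_{\rm right}-1$ are $\zeta$ and $1-\zeta$ times fixed nonzero nonnegative functions. This proves the second formula.

Next, $\Cal T_1=\int_{\partial\Cal V}(\mathbb Tn)_1+O(\delta)$. Take a point of $\partial\Cal V$ with $d_-\le-C\eb^2$. By \eqref{bar}, $|\psi|\le C\eb^4$ in its $\eb^2$-neighborhood. Since $\Delta\psi$ is bounded, $\mathbb T=O(\eb^4)$ at this point. The rest of $\partial\Cal V$ consists of two arcs of length $O(\sqrt\eb)$, on which the same reasoning gives $\mathbb T=O(\eb^2)$.

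At height $x_2=\sqrt\eb z$ on these arcs the overlap is $\eb(l+o(1))$, where $l=1+\xi-z^2/3$ for the ring and $l=1-\xi-z^2$ for the sun. Around such a point stretch the coordinates by $1/\eb$. Along subsequences, $\eb^{-2}\psi$ converges in $C^1_{loc}$ to an entire solution $w$ of $\Delta w\in\partial|w|$. Since $|\psi-\psi_0|\le C\eb^2$, it differs by a bounded function from the solution
\begin{equation}\label{1D}
w_0=\tfrac12t|t|+\tfrac12lt.
\end{equation}
Here $t$ is the normal coordinate, directed into the planet and measured from the middle of the overlap. By monotonicity, $(w-w_0)_\pm$ are bounded subharmonic functions on $\R^2$, hence constants. The equation then forces $w=w_0$. Consequently
$$\eb^{-2}\mathbb T_{11}\to\tfrac12(w_0')^2-|w_0|=l^2/8.$$
On the two arcs $n\to(\pm1,0)$. Integrating $l^2/8$ over $\{z:l>0\}$ gives the first formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.aux}]
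Apply Schauder's theorem to the map \eqref{map}, combined with $\xi\mapsto\xi-\Cal T_1$ and $\zeta\mapsto\zeta-\Cal T_2$ truncated to $[-1,1]$ and $[0,1]$. By Lemma \ref{L.force}, a fixed point cannot have $\xi$ or $\zeta$ at an endpoint. So $\Cal T_1=\Cal T_2=0$.

Write $Z=z_1Z_1+z_2Z_2$. Since $\psi$ is $C^1$-close to the tangent configuration,
$$\Cal T_1=cz_1+o(|z|),\qquad\Cal T_2=4cz_2+o(|z|),\qquad c=\|\partial_1\phi\|^2.$$
Hence $Z=0$. The equality $\Cal T_1=0$ also keeps $\xi$ away from $\pm1$. So $l\ge c>0$ at the contact points, and the last assertion follows from the convergence to \eqref{1D}.
\end{proof}

\section{The pump}\label{s5}
We show that $u=\nabla^\perp\psi$ solves the Navier--Stokes equations up to a drag and a small error. First we describe $\psi$ in the dead zone.

\begin{lemma}\label{L.pin}
Let $K$ be large and then $\eb$ small. Then $\psi=\delta\Psi$ on $N\setminus\Cal B_3$. Near $\partial D\setminus\Cal B_3$ the function $w=|\psi|-\delta b$ is nonnegative and solves
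\begin{equation}\label{obst}
\Delta w=\big(1-\mu w-\delta(\mu b+\Delta b)\big)\one_{\{w>0\}}.
\end{equation}
In the box of each site $\{w>0\}=\{y_2>g(y_1)\}$, where $\frac12\le g'\le2$ and $|g''|\le C$.
\end{lemma}
\begin{proof}
Fix a small $r$, depending only on the geometry. Let $x_0$ be close to $\overline D\setminus\Cal B_3$ and at distance at least $2r$ from the negative vortices. In the $r$-neighborhood of $x_0$, \eqref{bar} gives $\psi\ge-4\delta$, so $\delta\Psi-\psi\le6\delta$. Where this function is positive, $\beta\le-\delta K$, and its Laplacian is at least $\delta(K-C)$. If $(K-C)r^2>24$, then (F1) gives $\psi(x_0)\ge\delta\Psi(x_0)$.

In the same way $\psi\le\delta\Psi$ away from the planets. Since $b=|\Psi|$ near $\partial D$, the first two assertions follow. The last one is (F3), because $w$ converges uniformly to the radial profile as $\eb\to0$.
\end{proof}

From now on $\eb$ is fixed, and constants may depend on it.

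\begin{theorem}\label{Th.pump}
There is $K_*$ such that, for small $\delta$ and $\nu=K_*\delta^2$, the field $u=\nabla^\perp\psi$ has the following properties.
\begin{itemize}
\item[(i)] $|\nabla u|\le C+g_0$, where $\|g_0\|\le C\delta$.
\item[(ii)] There is a drag $\dd$ for $u$, compactly supported in $B$, such that for all solenoidal $w\in H^1(\R^2)$
\begin{equation}\label{neg}
\big|\langle-\nu\Delta u+(u,\nabla)u+\dd,w\rangle\big|\le C\nu(\|w\|+\delta\|\nabla w\|).
\end{equation}
\item[(iii)] In one of the rectangles $\Cal R$ we have $\psi=\delta\Psi$ and $\dd=-\delta\nabla\Pi$. Here $\Pi$ depends only on the longitudinal coordinate, is constant near the ends, and decreases along the flow by at least $1/2$.
\end{itemize}
\end{theorem}
\begin{proof}
(i) On compact subsets of $D$ both $\psi$ and $\Delta\psi$ are $O(\delta)$, so $\|\nabla^2\psi\|\le C\delta$ there. Elsewhere we use (F2). Near $\partial D\setminus\Cal B_3$ it applies to \eqref{obst}. In the remaining places it applies to \eqref{aux}, since there the jumps of $\partial_t\Cal F$ occur at constant levels of $t$ and its values are Lipschitz in $x$, uniformly in $\delta$.

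(ii) Call a distribution {\it negligible} if it obeys the bound in \eqref{neg}. Gradients and fields of size $O(\nu)$ in $L^2$ are negligible. So is $\nu\chi\nabla^\perp g$, if $g=O(\delta)$ and $\chi$ is a fixed cut-off. We have
$$(u,\nabla)u-\nu\Delta u=\nabla\tfrac12|u|^2-\Delta\psi\,\nabla\psi-\nu\nabla^\perp\Delta\psi,$$
and by \eqref{aux} this equals $E-\nu\nabla^\perp\beta+\nu\mu u$ plus a gradient. We must therefore show that $\nu\nabla^\perp\beta-E$ is a drag plus a negligible term. We localize $\nabla^\perp\beta$ by a fixed partition of unity $\{\chi\}$, one element of which equals $1$ on the pump zones.

{\it Away from the sites and pump zones}, locally $\beta=H(\psi)+O(\delta)$ a.e., where $H$ is a nondecreasing step function. Approximate $H$ pointwise and boundedly by smooth nondecreasing functions $H_n$. Then $\chi\nabla^\perp H(\psi)$ is the $H^{-1}$-limit of the drags $\chi H_n'(\psi)u$. For large $n$ the error is negligible.

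{\it In a pump zone}, the step parts of $M_t$ are treated in the same way. Up to an $O(\nu)$ term, what remains of $\nu\nabla^\perp\beta-E$ is
$$\nu\delta^{-1}\alpha_2q_\kappa''\,u-\delta\eb^{-1}M_s\nabla s.$$
By Theorem \ref{Th.aux}, near this zone $\nabla s=\alpha u+\tilde\alpha\nabla\psi$, where $0<\alpha\le C$ and $\tilde\alpha$ is bounded in $H^1\cap L^\infty$. Let $X(s,t)=\int_0^tM_s\,dt$, a bounded Lipschitz function. After cutting off $\tilde\alpha$ outside the zone,
$$\delta M_s\tilde\alpha\nabla\psi=\nabla\big(\delta^2X\tilde\alpha\big)+O_{L^2}(\delta^2),$$
which is negligible. The term left over is $\delta\big(K_*\alpha_2q_\kappa''-\eb^{-1}\alpha M_s\big)u$. By \eqref{M} it is a drag if $K_*$ is large.

{\it At a site}, in the coordinates $y$ we have $u=\nabla_y^\perp|\psi|$ and $|\beta|=\one_{\{y_2>g\}}+O(\delta)$. Below the graph, $u=(0,-\delta b'(y_1))$ points upwards or vanishes. Approximate the indicator by $H_n(y_2-g(y_1))$, with $H_n'\ge0$ supported in the negative half-line. Then
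$$\nabla_y^\perp H_n=H_n'\cdot(1,g')=-\frac1{g'}\nabla H_n+H_n'\cdot\Big(0,\ g'+\frac1{g'}\Big).$$
The last term is a drag. The preceding one, multiplied by $\nu\chi$, is a gradient plus $O(\nu)$, because $g''$ is bounded.

{\it In the dead zone}, by \eqref{E} it remains to treat $-\delta\one_N\nabla b$ and its mirror image. Define a Lipschitz function $\Pi$ as follows.
\begin{itemize}
\item $\Pi=b$ in $\Cal B_4$ and outside $N$.
\item In a through tube, $\Pi=A$ before $\Cal R$ and $\Pi=1$ after it. Inside $\Cal R$ it decreases smoothly with the longitudinal coordinate.
\item In a tube leading to a site, $\Pi=A$ up to the box. In the box, below the graph, $\Pi=b(g^{-1}(y_2))$. This agrees with $b$ on the graph.
\item On the rest of $N$, $\Pi$ is any Lipschitz extension. There $u=0$ by Lemma \ref{L.pin}.
\end{itemize}
Then $\one_N\nabla(\Pi-b)=\nabla(\Pi-b)$ is a gradient, and $-\delta\one_N\nabla\Pi$ is a drag. This proves (ii).

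(iii) The drops of $\Pi$ in the two rectangles are $\zeta$ and $1-\zeta$. We take the larger one.
\end{proof}

\section{Counting the unstable eigenvalues}\label{s6}
\begin{theorem}\label{Th.Br}
Let $\Omega\supset\overline B$ be a bounded domain. For all small $\nu$ there are a bounded $\sigma\ge0$, compactly supported in $B$, and a solution $\bar u$ of \eqref{Br} such that
$$\|f\|\le C\nu,\qquad\ind^+(\bar u)\ge c/\nu.$$
\end{theorem}

We insert the laminate into the pump, correct the result to an exact solution, and then count. Let $\gamma$ be a large constant. Put $v=\sqrt{\gamma\nu}$ and $\ell=\sqrt{\nu/\gamma}$, both of order $\delta$.

\subsection{Inserting the laminate}
In the rectangle $\Cal R$ of Theorem \ref{Th.pump}, choose coordinates with origin on the axis of the tube and with the flow directed along $(W,1)$. Modify $\Psi$ smoothly inside $\Cal R$ so that the tube has a narrow straight neck, and $\delta\nabla^\perp\Psi=v(W,1)$ near the origin. This modification does not depend on $\delta$.

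For small fixed $r,\eta$ let $Q=[-r,r]\times[-\eta r,\eta r]$ and
$$a(x)=a_*\chi(x_1/r)\chi(x_2/(\eta r)),$$
where $\chi\in C_0^\infty(-1,1)$, $0\le\chi\le1$, and $\chi=1$ on $[-\frac12,\frac12]$. Add $\nu a(x)\sin(x_2/\ell)$ to the stream function. We keep the name $u$ for the new velocity.

Write $\langle\sigma_{a,P}\rangle=k_1(a)P+k_2(a)$, where $k_1(0)=1/W$ and $k_2(0)=0$. Solve the transport equation
$$\partial_2\pi=k_1(a)\partial_1\pi+k_2(a),\qquad P(x):=\partial_1\pi.$$
Take smooth data $P(x_1,0)\ge0$, supported in $|x_1|<3r$, equal to $P_*$ for $|x_1|\le r/4$, equal to $60$ for $r/3\le|x_1|\le2r$, and monotone between these two regions. Along the characteristics $P$ changes only where $\partial_1a\ne0$, and by $O(\eta)$ in total. So for small $\eta$ we have $P\ge0$ everywhere, $30\le P\le90$ in $Q$, and $(a,P)=(a_*,P_*)$ near the origin.

In $Q$ set $\sigma=\gamma\sigma_{a(x),P(x)}(x_2/\ell)$. By \eqref{lam},
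$$-\nu\Delta u+(u,\nabla)u+\sigma u=\gamma v\big(P,\sigma_{a,P}(x_2/\ell)\big)+O(\nu)=\gamma v\nabla\pi+\nabla q+O(\nu).$$
Here $q$ is $\gamma\nu$ times a periodic primitive of $\sigma_{a,P}-\langle\sigma_{a,P}\rangle$, and it vanishes where $a=0$.

Outside $Q$, $\nabla\pi$ is a nonnegative multiple of $(W,1)$. It is supported in a strip of width $O(r)$ across the neck, and $\pi$ increases by $O(r)$ across this strip. Choose $r$ so small that $\gamma v\pi/\delta$ increases by less than $1/2$. In the tube replace $\Pi$ by $\tilde\Pi=\pi_1-\gamma v\pi/\delta$, where $\pi_1$ is a nonincreasing function of the longitudinal coordinate. We let $\pi_1$ vary only in another part of the neck and choose it so that $\tilde\Pi=\Pi$ at both ends. Outside the tube $u=0$, and there we extend $\tilde\Pi$ so that it equals $\Pi$ near $\partial\Cal R$.

Take $\dd=\sigma u$ in $Q$ and $\dd=-\delta\nabla\tilde\Pi$ in $\Cal R\setminus Q$. This is a drag for the new $u$, and modulo gradients
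$$-\nu\Delta u+(u,\nabla)u+\dd=g+f_0,\qquad\|f_0\|\le C_\gamma\nu.$$
Here $g$ is the residual of Theorem \ref{Th.pump}. It obeys the bound in \eqref{neg} with a constant independent of $\gamma$.

\subsection{An exact solution}
Outside $Q$ put $\sigma=|\dd|/(|u|+\iota)$, with $\iota>0$. Then
$$|(\sigma u-\dd,w)|\le(\iota\|\dd\|_{L^1})^{1/2}(\sigma w,w)^{1/2},$$
and we choose $\iota$ so that the first factor is at most $\nu$.

For small $\delta$ we have $|\nabla u|\le21\gamma$ in $Q$ and $|\nabla u|\le1$ in $\Cal R\setminus Q$. Theorem \ref{Th.pump}(i) and the inequality $\|w\|_{L^4}^2\le C\|w\|\,\|\nabla w\|$ give
\begin{equation}\label{form}
|((w,\nabla)u,w)|\le\frac\nu2\|\nabla w\|^2+C_0\|w\|^2+21\gamma\|w\|_{L^2(Q)}^2,
\end{equation}
with $C_0$ independent of $\gamma$. Put $\Lambda=C_0+21\gamma+1$. The Galerkin method yields $z\in V$ with
$$-\nu\Delta z+(\sigma+\Lambda)z+(u+z,\nabla)z+(z,\nabla)u+\nabla p=-g-(\sigma u-\dd).$$
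The energy estimate gives
\begin{equation}\label{z}
\|z\|^2+\nu\|\nabla z\|^2\le C\nu^2,
\end{equation}
again with $C$ independent of $\gamma$. Thus $\bar u=u+z$ solves \eqref{Br} with $f=f_0-\Lambda z$, and $\|f\|\le C_\gamma\nu$. By \eqref{z}, estimate \eqref{form} also holds for $\bar u$, with a larger $C_0$ which is still independent of $\gamma$. We now fix $\gamma\ge2C_0/\lambda_*$.

\subsection{The trace}
Let $L=\Cal L/\gamma$, where $\Cal L$ is the linearization at $\bar u$. Let $L'$ be obtained from $L$ by adding the friction $21\cdot\one_Q$. By \eqref{form}, the spectrum of $L'$ lies in $\Ree\lambda\le\lambda_*/2$.

For large real $\lambda$ put $R=(\lambda-L)^{-1}$ and $R'=(\lambda-L')^{-1}$, both composed with the Leray projector. The forms of $\lambda-L$ and $\lambda-L'$ dominate $\|w\|^2+\frac12\ell^2\|\nabla w\|^2$. The $n$-th Stokes eigenvalue is at least $cn$. Hence both resolvents satisfy
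\begin{equation}\label{Sch}
\|Rw\|+\ell\|\nabla Rw\|\le C\|w\|,\qquad\|R\|_{S_3}^3\le C\ell^{-2},
\end{equation}
where $S_3$ is the Schatten class.

\begin{lemma}\label{L.tr}
Let $\Theta(\lambda)=\int_QT_{a(x),P(x)}(\lambda)\,dx$. For large real $\lambda$,
$$\lim_{\nu\to0}\ell^2\Tr(R^3-R'^3)=\Theta(\lambda)-\Theta(\lambda+21).$$
\end{lemma}
\begin{proof}
The resolvent identity gives
$$\Tr(R^3-R'^3)=21\sum_{i=1}^3\Tr(\one_QR^{4-i}R'^i).$$
Let $\Cal P_n$ be the projector onto fields that are constant on each square of the grid of mesh $2\pi\ell/n$ contained in $Q$, and vanish elsewhere. The Poincar\'e and trace inequalities and \eqref{Sch} give $\|(\one_Q-\Cal P_n)R\|\le Cn^{-1/2}$. So replacing $\one_Q$ by $\Cal P_n$ changes $\ell^2\Tr$ by $O(n^{-1/2})$. What remains is a sum of bounded terms $(R^{4-i}R'^ie,e)$, where $e$ is the normalized indicator of a square times a unit vector.

Stretch the coordinates by $1/\ell$ around a period cell near an interior point $x_0$ of $Q$, and divide velocities by $v$. By \eqref{z}, the stretched $z$ is bounded in $H^1(\R^2)$. So it tends to zero locally around all but a vanishing proportion of the cells. Around the remaining cells, the coefficients of $L$ converge locally to those of the laminate with parameters $(a(x_0),P(x_0))$.

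If $w_\nu\rightharpoonup w$ in $L^2(\R^2)$, then $Rw_\nu$ is bounded in $H^1$. Any weak limit solves the resolvent equation of the laminate, which is uniquely solvable for large $\lambda$. The same holds for $R'$, with $\lambda+21$ in place of $\lambda$. Iterating, we see that each term converges to the corresponding matrix element for the laminate. Summing over the cells and then letting $n\to\infty$, we obtain the integral over $Q$ of the traces per unit area. By the resolvent identity for the laminate, this is the stated limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.Br}]
Suppose that $\ell^2\ind^+(\bar u)\to0$ along a sequence $\nu\to0$. Let $\lambda_n$ and $\lambda_n'$ be the eigenvalues of $L$ and $L'$, and put
$$F_\nu(\lambda)=\ell^2\sum_{\Ree\lambda_n\le0}(\lambda-\lambda_n)^{-3}-\ell^2\sum_n(\lambda-\lambda_n')^{-3}.$$
By Weyl's inequality and \eqref{Sch}, the functions $F_\nu$ are holomorphic and locally uniformly bounded in $\Ree\lambda>\lambda_*/2$. For large real $\lambda$, Lidskii's theorem and our assumption give
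$$F_\nu(\lambda)=\ell^2\Tr(R^3-R'^3)+o(1).$$
By Montel's theorem and Lemma \ref{L.tr}, $\Theta(\lambda)-\Theta(\lambda+21)$ coincides for large $\lambda$ with a function holomorphic in $\Ree\lambda>\lambda_*/2$. By Lemma \ref{L.lam}(i), the two functions agree on all of $(\lambda_*,\infty)$. Hence $\Theta$ stays bounded as $\lambda\downarrow\lambda_*$.

But $(a,P)=(a_*,P_*)$ on an open set, so Lemma \ref{L.lam}(ii) and (iii) give $\Ree\Theta\to-\infty$. This contradiction shows that $\liminf\ell^2\ind^+(\bar u)>0$.
\end{proof}

\section{Main results}\label{s7}
We begin with no-slip boundary conditions.

\begin{proof}[Proof of Theorem \ref{Th.main}]
Rescaling space, time and velocity changes neither the Grashof number nor the instability index. So we may assume that $B_0=B$ and choose the viscosity freely. Apply Theorem \ref{Th.Br} and then Lemmas \ref{L.holes} and \ref{L.ind}. We obtain a perforated domain and an equilibrium of \eqref{NS} in it with $\|f\|\le2C\nu$ and $\ind^+\ge c/\nu$. Its Grashof number is at most $2C|\Omega|/\nu$. It remains to take $\nu=2C|\Omega|/G$.
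\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor.fix}]
Fix $\nu$, a smooth bounded domain $\Omega_0$ and a point $x_*\in\partial\Omega_0$. We construct smooth domains $\Omega_n$ and radii $\rho_n\to0$ inductively, starting with $\rho_0=1$.

Choose a disc compactly contained in $\Omega_{n-1}\cap\{|x-x_*|<\rho_{n-1}\}$. Theorem \ref{Th.main} gives a constant $c_n$ and, for any large $G$, a domain $\Omega_n$ and an equilibrium with Grashof number at most $G$ and index at least $c_nG$.

If closed sets shrinking to $x_*$ are removed from $\Omega_n$, the resulting domains approximate $\sigma=0$, since every compactly supported field eventually belongs to their spaces $V$. By Lemma \ref{L.ind} there is therefore $\rho_n\le\rho_{n-1}/2$ such that any further perforation within distance $\rho_n$ of $x_*$ leaves an equilibrium with index at least $c_nG$ and Grashof number $G_n\le2G$. By \eqref{up}, $G_n\ge c'c_nG$. So $G$ can be chosen in advance to ensure $G_n\ge n$ and $\varphi(G_n)\ge2/c_n$.

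The domain $\bigcap_n\Omega_n$ then has the required property.
\end{proof}

We turn to the periodic case. The logarithm in \eqref{log} comes from an $L^\infty$-estimate for $\sum_j|u_j|^2$. We avoid it by estimating the relevant bilinear sum frequency by frequency, in the spirit of Rumin's method \cite{Rum}.

\begin{lemma}\label{L.orth}
Let $\omega_1,\dots,\omega_n$ be real, $L^2$-orthonormal functions with zero mean on the torus. Put $u_j=\nabla^\perp\Delta^{-1}\omega_j$ and $T=\sum_j\|\nabla\omega_j\|^2$. Then
$$\Big\|\sum_ju_j\omega_j\Big\|\le CT^{1/4}.$$
\end{lemma}
\begin{proof}
Let $e_k=(2\pi)^{-1}e^{ik\cdot x}$, $k\in\mathbb Z^2\setminus\{0\}$, and let $\Cal P$ be the orthogonal projector onto the span of the $\omega_j$. Expanding each $u_j$ in a Fourier series gives
$$\sum_ju_j\omega_j=\sum_k(\nabla^\perp\Delta^{-1}e_k)\,\overline{\Cal Pe_k}.$$
We have $\|\nabla^\perp\Delta^{-1}e_k\|_\infty\le|k|^{-1}$, $\|\Cal Pe_k\|\le1$ and $\sum_k|k|^2\|\Cal Pe_k\|^2=T$. Hence, for any $J\ge1$,
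$$\Big\|\sum_ju_j\omega_j\Big\|\le\sum_{|k|\le J}\frac1{|k|}+T^{1/2}\Big(\sum_{|k|>J}\frac1{|k|^4}\Big)^{1/2}\le C\Big(J+\frac{T^{1/2}}J\Big).$$
Take $J=T^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.per}]
We use volume contraction for the vorticity $\omega=\Rot u$ in $L^2$, as in \cite{CFT,DG}. Let $q(n)$ be the upper long-time average, over the attractor, of the maximal $n$-dimensional trace of the linearized equation. If $q(n)$ is majorized by a concave function vanishing at $n_*$ and negative beyond it, then $\dim_f\Cal A\le n_*$, see \cite{CI}.

Transport by $u$ is skew-symmetric. So, by Lemma \ref{L.orth} and Young's inequality, the trace on an orthonormal family $\omega_1,\dots,\omega_n$ satisfies
\begin{align*}
-\nu T-\int\nabla\omega\cdot\sum_ju_j\omega_j&\le-\nu T+C\|\nabla\omega\|\,T^{1/4}\\
&\le-\frac\nu2T+C\nu^{-1/3}\|\nabla\omega\|^{4/3}.
\end{align*}
We have $T\ge cn^2$. The enstrophy balance bounds the long-time average of $\|\nabla\omega\|^2$ by $\|f\|^2/\nu^2$, uniformly on the attractor. Therefore
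$$q(n)\le-c\nu n^2+C\nu G^{4/3},$$
and $\dim_f\Cal A\le CG^{2/3}$. This is the dimension in the $H^1$-norm of the velocity, which majorizes the dimension in $L^2$.
\end{proof}

\end{document}
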